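\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\bf E}}
\newcommand{\IP}{{\bf P}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cR}{{\cal R}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\dv}{\mathop{\rm div}\n olimits}
\renewcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\def\lan{\langle}
\def\ran{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Suppression of blow-up in the 3d Navier--Stokes equations by additive noise.}
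\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Navier--Stokes equations on the three-dimensional torus with an
additive force, white in time and smooth in space:
$$
\dot u+(u\cdot\nabla)u+\nabla p=\Delta u+h(x)\dot\beta(t),\qquad \dv u=0.\qquad(*)
$$
Here $\beta$ is one scalar Brownian motion. Given a ball in $H^s$, $s>1/2$, a time $T$ and
$\delta>0$, we construct a trigonometric polynomial $h$ such that, with probability at
least $1-\delta$, no solution of $(*)$ which starts in the ball blows up on $[0,T]$.
If the noise is switched off at a suitable moment, these solutions stay strong for
all time. Results of this kind were known for multiplicative noises.
The proof is by averaging. The noise creates a steady small-scale flow, and this flow acts on
large scales as a strong dispersion with a nonresonant spectrum. The corresponding
{\it effective equation} is the linear Stokes system.
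\end{abstract}

\noindent{\it Key words:} Navier--Stokes equations, regularisation by noise, averaging,
effective equations, nonresonance.

\tableofcontents

\section{Introduction}\label{s0}
In \cite{Kuk11} Kuksin studied damped and driven Schr\"odinger equations with a large
linear part whose frequencies are rationally independent. He showed that such spectra
are typical, and that in the limit the solutions are described by an {\it effective
equation}, obtained by averaging over the linear flow. This equation is parabolic, and the
conservative part of the nonlinearity does not enter it.

In the Navier--Stokes system the whole nonlinearity is conservative. An averaging of the
same kind would erase it and leave the Stokes system, whose solutions do not blow up. The
obstacle is that the equations contain no fast linear flow to average over. In this work we
show that a random force can create such a flow, and we apply this to the problem of
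regularisation by additive noise.

More precisely, we study the equations
\begin{equation}\label{0.1}
\dot u-\Delta u+B(u,u)=g(t,x)+h(x)\dot\beta(t),\qquad u(0)=u_0,\qquad x\in\T^3=\R^3/2\pi\Z^3 .
\end{equation}
All vector fields are divergence free and have zero mean value,
$$
B(u,v)=\tfrac12P\dv(u\otimes v+v\otimes u),
$$
$P$ is the Leray projection and $\beta$ is a standard real Wiener process. The viscosity
has been scaled to one, which is no restriction. The force $g$ is a part of the data, and the
reader may take $g=0$. We fix $s>1/2$, denote by $\|\cdot\|_s$ the norm of the Sobolev space
$H^s$, and set
$$
\cF_R=\Big\{(u_0,g)\ \Big|\ \|u_0\|_s+\int_0^\infty\|g(t)\|_s\,dt\le R\Big\}.
$$
For any such data the problem \eqref{0.1} has a unique strong solution in $H^s$, defined up to a
possible blow-up time (see Section~\ref{s1.2}).

Whether a noise can improve the theory of the 3d Navier--Stokes equations is an old
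problem, see \cite{Fla11}. Flandoli and Luo \cite{FL21} proved that for any ball of initial data
a suitable {\it transport} noise in the vorticity equation prevents blow-up with probability
close to one. The usual model of a randomly stirred fluid, however, is the equation with an
{\it additive} noise, and for it we know of no such result. This leads to two questions.
\medskip

\noindent
Q1. Given $R$, is there an additive noise which with probability close to one prevents
blow-up for all data in $\cF_R$?
\smallskip

\noindent
Q2. Can the same be done by a deterministic force which depends neither on time nor on
the data?
\medskip

Both answers are affirmative.

\begin{theorem}\label{tA}
For any $s>1/2$ and $R,T,\delta>0$ there exist a real divergence-free trigonometric polynomial
$h(x)$ with zero mean, a time $T_1\ge T$ and an event of probability at least $1-\delta$ on which
the following holds for all $(u_0,g)\in\cF_R$ simultaneously.

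i) The strong solution of \eqref{0.1} exists on $[0,T]$.

ii) If $g(t)=0$ for $t>T$ and the noise in \eqref{0.1} is switched off at the time $T_1$, then the
strong solution exists for all $t\ge0$.
\end{theorem}

The polynomial $h$ may be taken arbitrarily small in $H^{-\theta}$ for any given $\theta>1$, and the
noise may be modified to be non-degenerate; see Section~\ref{s4.3}. We derive Theorem~\ref{tA}
from the answer to Q2 (a more detailed statement is Theorem~\ref{t3.3}):

\begin{theorem}\label{tB}
For any $s>1/2$ and $R>0$ there exists a trigonometric polynomial $f(x)$ such that for all
$(u_0,g)\in\cF_R$ the strong solution of
\begin{equation}\label{0.2}
\dot u-\Delta u+B(u,u)=g(t,x)+f(x),\qquad u(0)=u_0,
\end{equation}
exists for all $t\ge0$. As $t\to\infty$, all these solutions converge to the same steady flow $U(x)$.
\end{theorem}

The proof consists of three limits. Let $\alpha$ be a real symmetric 3-tensor and let
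$D_\alpha v=P\dv\alpha(v)$, where $\alpha(v)$ is the matrix $\alpha(v,\cdot,\cdot)$. This is a skew-symmetric
operator of first order. Consider the auxiliary equation
\begin{equation}\label{0.3}
\dot v-\Delta v+\Lambda D_\alpha v+B(v,v)=g .
\end{equation}
In Section~\ref{s1.3} we prove that for a typical $\alpha$ three waves of $D_\alpha$ can be in resonance
only if their wave vectors are parallel. On such waves $B$ vanishes. So, as in \cite{Kuk11}, the
conservative nonlinearity drops out when $\Lambda\to\infty$, and for large $\Lambda$
eq.~\eqref{0.3} has global solutions. This is done in Section~\ref{s2}.

In Section~\ref{s3} we linearise the Navier--Stokes equations at a steady flow
$U=M^{2/3}V(Mx)$. When $M\to\infty$, this flow acts on large scales as a first order
operator whose coefficients are cubic in $V$. We show that every operator $\Lambda D_\alpha$ arises in
this way. So \eqref{0.3} is the effective equation for \eqref{0.2}, where $f$ is the force which
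sustains $U$. This gives Theorem~\ref{tB}.

Finally, in Section~\ref{s4} we choose a noise with frequencies of order $N\gg M$ in such a way that the
quadratic self-interaction of the motion it excites converges to $f$ as $N\to\infty$.
\smallskip

We stress what is not proved. As in \cite{FL21}, the noise depends on the size of the data and on the
admissible probability of failure. It is not homogeneous in space. We make no claim
about an arbitrary given noise, nor about a noise which acts for an infinite time.
\medskip

\noindent
{\bf Earlier work.} The closest result is that of \cite{FL21}. Its mechanism, an enhanced dissipation,
was developed further in \cite{FHLN22} for deterministic transport terms and in \cite{Agr24} for a
transport noise in the velocity equation with a small hyperviscosity. For linear multiplicative
noises, which act as a damping, see \cite{GV14,RZZ14}. In all these works the perturbation depends on the
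solution. For additive noises it was known that there are Markov selections with good
continuity properties \cite{DD03,FR08}, and that weak solutions outside the Leray class are
not unique in law \cite{HZZ24}. In \cite{DP22} an additive noise on a separate small-scale component
is shown to produce a transport noise on the large scales. The controllability theory
\cite{AS05,Shi06} provides forces for which the solution is regular, but these forces depend on the
initial state. Fast oscillating forces were used in \cite{CMTZ16} to stabilise the
long-time dynamics; in the 3d case global solutions are obtained there for small data.

Each of our three steps has a predecessor. That a strong dispersion can regularise a 3d flow is known for
the Coriolis force, see \cite{BMN99}, and \cite{FM12} for the randomly forced equations; there the
dispersion is a part of the model. The first order action of a small-scale flow on large scales is
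the anisotropic kinetic alpha effect, found by formal expansions in \cite{FSS87} (also see
\cite{DF91}). It is usually regarded as a source of instability, while we tune it to be purely dispersive.
Producing a low-frequency force by the interaction of two high modes is the device of
\cite{AS05}. Our function spaces are subcritical versions of those in \cite{LL11}.
\bigskip

\noindent{\it Agreements.} By $C$ and $c$ we denote positive constants which do not depend on the data
in $\cF_R$ or on the parameter that is being sent to infinity ($\Lambda$ in Section~\ref{s2}, $M$ in
Section~\ref{s3}, $N$ in Section~\ref{s4}). They may depend on everything chosen before that parameter.
Linear and bilinear operators are extended to complex fields without change of notation.

\noindent{\it Notations.} We write $u=\sum u_ke^{ik\cdot x}$. For $k\in\R^3\setminus\{0\}$, $P_k$ is the
orthogonal projection to the plane $k^\perp$. The mean value over $\T^3$ is denoted by $\lan\cdot\ran$, and
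$\p_a=a\cdot\nabla$.

\section{Preliminaries}\label{s1}
\subsection{Apriori estimates.}\label{s1.1}
For $r\in\R$ let $W^r$ be the space of divergence-free fields with zero mean and a finite norm
$$
|u|_r=\sum_{k\ne0}|k|^r|u_k| .
$$
By the Cauchy inequality, $H^{s'}\subset W^r$ if $r<s'-3/2$. We fix once and for all a number $\rho$ such that
$$
0<\rho<\tfrac14,\qquad 2\rho<s-\tfrac12 .
$$
Then $H^{s+1}\subset W^\rho\subset L_\infty$, and there is $K=K(s,R)$ such that
\begin{equation}\label{1.1}
|u_0|_{2\rho-1}+\int_0^\infty|g|_{2\rho-1}\,dt\le K\qquad\forall\,(u_0,g)\in\cF_R .
\end{equation}
Since $|B(u,v)_m|\le|m|\sum_{k+l=m}|u_k||v_l|$ and $|k+l|^\rho\le2|k|^\rho|l|^\rho$, we have
\begin{equation}\label{1.2}
|B(u,v)|_{\rho-1}\le2|u|_\rho|v|_\rho .
\end{equation}
We will use the spaces
$$
X=L_2(\R_+;W^\rho),\qquad Y=C_b(\R_+;W^{\rho-1})\cap L_1(\R_+;W^{\rho+1}),\qquad Z=L_1(\R_+;W^{\rho-1}).
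$$
The norm in $Y$ is the sum of the two norms. As $|u|_\rho^2\le|u|_{\rho-1}|u|_{\rho+1}$, we have
$\|u\|_X\le\frac12\|u\|_Y$.

Let $\fS$ be the space of real symmetric trilinear forms on $\R^3$. For $\alpha\in\fS$ the operator $D_\alpha$
is a Fourier multiplier,
$$
(D_\alpha v)_k=iP_k\,\alpha(k)\,v_k,\qquad \alpha(k)=\alpha(k,\cdot,\cdot).
$$
The operator $P_k\alpha(k)$ is real and symmetric on $k^\perp$. Hence the semigroup
$S(t)=e^{t(\Delta-D_\alpha)}$ multiplies each $|v_k|$ by $e^{-|k|^2t}$. Denote
$$
\cI F(t)=\int_0^tS(t-t')F(t')\,dt',\qquad \cB(u,v)=\cI B(u,v).
$$
If $y=S(\cdot)y_0+\cI F$, then summing over $k$ we get
$$
|y(t)|_{\rho-1}+\int_0^t|y|_{\rho+1}\,dt'\le|y_0|_{\rho-1}+\int_0^t|F|_{\rho-1}\,dt' .
$$
Together with \eqref{1.2} this gives
\begin{equation}\label{1.3}
\|y\|_Y\le2\big(|y_0|_{\rho-1}+\|F\|_Z\big),\qquad \|\cB(u,v)\|_Y\le4\|u\|_X\|v\|_X .
\end{equation}
These estimates do not depend on $\alpha$, and they hold on any time-interval.
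All three limits below are justified by the next lemma.

\begin{lemma}\label{l1.1}
For any $A\ge0$ there are $\eta(A)>0$ and $C(A)$, independent of $\alpha$, with the following property.
Let $E$ be one of the spaces $X,Y$, and let $\|\bar v\|_X\le A$. Let $\Theta$ be a map from the unit ball of $E$ to $E$ whose
Lipschitz constant and the norm $\|\Theta(0)\|_E$ are at most $\eta(A)$. Then the equation
\begin{equation}\label{1.4}
w+2\cB(\bar v,w)+\cB(w,w)=\Theta(w)
\end{equation}
has a solution with $\|w\|_E\le C(A)\|\Theta(0)\|_E$.
\end{lemma}
\noindent{\it Proof.} First we solve the linear equation $w+2\cB(\bar v,w)=w^0$, where $w^0\in E$. For $y=w-w^0$ it reads
$y=-2\cB(\bar v,w^0+y)$. Split $\R_+$ into at most $1+64A^2$ intervals $J$, on each of which
$\|\bar v\|_{X(J)}\le1/8$. If $t_J$ is the left end of $J$, then by \eqref{1.3}
$$
\|y\|_{X(J)}\le\tfrac12\|y\|_{Y(J)}\le|y(t_J)|_{\rho-1}+\tfrac12\big(\|w^0\|_X+\|y\|_{X(J)}\big).
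$$
So on $J$ the equation is uniquely solved by contraction, and
$\|y\|_{Y(J)}\le4|y(t_J)|_{\rho-1}+2\|w^0\|_X$. Passing through the intervals one by one, we see that the operator
$\Id+2\cB(\bar v,\cdot)$ is invertible in $E$, and the norm of its inverse is at most some $C_1(A)\ge1$.

Apply this inverse to \eqref{1.4} and take $\eta(A)=(34C_1^2)^{-1}$. We get a fixed point problem in the ball of
radius $r=2C_1\|\Theta(0)\|_E$ for a map with the Lipschitz constant $C_1(\eta+8r)\le1/2$. This map preserves the
ball, and the assertion follows.\qed
\medskip

In particular, taking $\alpha=0$, $\bar v=0$ and $\Theta\equiv e^{t\Delta}u_0$, we find $c_0\in(0,1]$ such that
\begin{equation}\label{1.5}
\begin{split}
&\text{if $|u_0|_{\rho-1}\le c_0$, then the unforced Navier--Stokes equations}\\
&\text{have a solution with $u(0)=u_0$ and $\|u\|_Y\le C$.}
\end{split}
\end{equation}

\subsection{Strong solutions.}\label{s1.2}
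Here $\alpha=0$. Let $z$ be the solution of the Stokes system with zero initial data, driven by the
noise (or by the force $f$). Then $z\in C(\R_+;H^s)\cap L_{2,loc}(\R_+;H^{s+1})$, and we understand
\eqref{0.1} and \eqref{0.2} pathwise, as the equation
\begin{equation}\label{1.6}
u=e^{t\Delta}u_0+\cI g+z-\cB(u,u).
\end{equation}
By the classical local theory (see \cite{FK64} and Chapter~5 of \cite{BCD11}), it has a unique maximal solution
$u\in C([0,\tau);H^s)\cap L_{2,loc}([0,\tau);H^{s+1})$, and $\|u(t)\|_s$ is unbounded as $t\to\tau$ if $\tau<\infty$.
This is what we call the strong solution. If $g$ and $z$ are smooth in $x$, then so is $u(t)$ for $0<t<\tau$.

Since $\|B(u,u)\|_{s-1}\le C|u|_{L_\infty}\|u\|_s$, we have
$$
\frac d{dt}\|u-z\|_s^2\le C|u|_{L_\infty}^2\|u\|_s^2+2\|g\|_s\|u-z\|_s .
$$
So $\tau<\infty$ implies $\int_0^\tau|u|^2_{L_\infty}dt=\infty$. Now let $u'\in L_{2,loc}(\R_+;W^\rho)$ be any solution of
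\eqref{1.6}. The difference $w=u-u'$ satisfies $w+\cB(u+u',w)=0$ on $[0,\tau)$, and it vanishes by the first part of the
proof of Lemma~\ref{l1.1}. Therefore
\begin{equation}\label{1.7}
\text{if \eqref{1.6} has a solution in $L_{2,loc}(\R_+;W^\rho)$, then it is a global strong solution.}
\end{equation}

\subsection{Spectral properties of $D_\alpha$.}\label{s1.3}
Denote by $\omega_1(k),\omega_2(k)$ the eigenvalues of $P_k\alpha(k)$ on $k^\perp$. We call a tensor $\alpha\in\fS$
{\it nonresonant} if for all non-parallel $k,l\in\Z^3\setminus\{0\}$ and all $j,j',j''\in\{1,2\}$
\begin{equation}\label{1.8}
\omega_j(k)+\omega_{j'}(l)-\omega_{j''}(k+l)\ne0 .
\end{equation}
Parallel vectors have to be excluded, since the symbol is homogeneous of degree one.

\begin{lemma}\label{l1.2}
Almost every $\alpha\in\fS$ is nonresonant.
\end{lemma}
\noindent{\it Proof.} Fix non-parallel $k,l$ and set $m=-k-l$. The symbol is odd, so the eight numbers \eqref{1.8} are the
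sums of an eigenvalue at $k$, an eigenvalue at $l$ and an eigenvalue at $m$. Their product is the determinant of the
tensor sum of the three operators, which is a polynomial in $\alpha$. As there are countably many pairs $(k,l)$, it suffices
to show that this polynomial is not identically zero.

Choose orthonormal coordinates in which $k$ lies on the first axis and $l$ lies in the plane $x_3=0$. For a non-zero $p$
in this plane put $p^*=(-p_2,p_1,0)/|p|$. In the basis $(p^*,e_3)$ of $p^\perp$ the operator $P_p\alpha(p)$ has the matrix
$$
\begin{pmatrix}\alpha(p,p^*,p^*)&\alpha(p,p^*,e_3)\\ \alpha(p,p^*,e_3)&\alpha(p,e_3,e_3)\end{pmatrix}.
$$
The first diagonal entry involves only the components of $\alpha$ without the index 3:
$$
|p|^2\alpha(p,p^*,p^*)=\alpha_{111}\,p_1p_2^2+\alpha_{222}\,p_1^2p_2+\alpha_{112}(p_2^3-2p_1^2p_2)+\alpha_{122}(p_1^3-2p_1p_2^2).
$$
The r.h.s. is an arbitrary cubic form in $(p_1,p_2)$. Since $k,l,m$ are pairwise non-parallel, we can choose these four
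components in such a way that $\alpha(p,p^*,p^*)=1$ for $p=k,l,m$. Let $\alpha_{123}\ne0$ be small, and let the remaining
independent components vanish. Then for $p=k,l,m$ the matrix is
$$
\begin{pmatrix}1&\sigma_p\\ \sigma_p&0\end{pmatrix},\qquad \sigma_p=\alpha_{123}\,\frac{p_1^2-p_2^2}{|p|},\qquad \sigma_k\ne0 .
$$
One of its eigenvalues is at least 1. The other lies in $[-\sigma_p^2,0]$ and is negative for $p=k$. So the sum of the three small
eigenvalues is negative, and the other seven sums are positive.\qed

\section{Averaging theorem.}\label{s2}
We fix a nonresonant $\alpha$ and study eq.~\eqref{0.3} with the initial condition $v(0)=u_0$. In this section $S,\cI$ and $\cB$
correspond to the tensor $\Lambda\alpha$. Let
\begin{equation}\label{2.1}
v^0=S(\cdot)u_0+\cI g
\end{equation}
be the solution of the linear part of the equation. In the frame which rotates with the group $e^{-t\Lambda D_\alpha}$ this is a
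solution of the Stokes system. By \eqref{1.1} and \eqref{1.3}, $\|v^0\|_Y\le2K$ and $\|v^0\|_X\le K$.

\begin{theorem}\label{t2.1}
For any $\vk>0$ there is $\Lambda_0$ such that for $\Lambda\ge\Lambda_0$ and all $(u_0,g)\in\cF_R$ eq.~\eqref{0.3} has a solution
$v\in Y$ with $v(0)=u_0$ and $\|v-v^0\|_Y\le\vk$.
\end{theorem}
\noindent{\it Proof.} The difference $w=v-v^0$ has to satisfy \eqref{1.4} with $\bar v=v^0$ and the constant map
$\Theta=-\cB(v^0,v^0)$. So by Lemma~\ref{l1.1} it suffices to check that
\begin{equation}\label{2.2}
\sup_{\cF_R}\|\cB(v^0,v^0)\|_Y\to0\quad\text{as}\quad\Lambda\to\infty .
\end{equation}
Let $a_{k1},a_{k2}$ be an orthonormal basis of $k^\perp$ formed by eigenvectors of $P_k\alpha(k)$. Consider the waves which
start at a time $\tau\ge0$,
$$
\phi_{kj\tau}(t,x)=e^{-(t-\tau)(|k|^2+i\Lambda\omega_j(k))}a_{kj}e^{ik\cdot x}\ \ \text{for }t\ge\tau,\qquad
\phi_{kj\tau}=0\ \ \text{for }t<\tau .
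$$
Then $v^0=\sum_{k,j}\int\phi_{kj\tau}\,\mu_{kj}(d\tau)$, where
$\mu_{kj}=(u_{0k}\cdot a_{kj})\delta_0+(g_k(\tau)\cdot a_{kj})\,d\tau$. By \eqref{1.1} the total variations of these measures satisfy
\begin{equation}\label{2.3}
\sum_{k,j}|k|^{2\rho-1}\|\mu_{kj}\|\le2K .
\end{equation}
We expand $\cB(v^0,v^0)$ accordingly and estimate $\Phi=\cB(\phi_{kj\tau},\phi_{lj'\tau'})$.

As $\|\phi_{kj\tau}\|_X\le|k|^{\rho-1}$, we always have $\|\Phi\|_Y\le4|k|^{\rho-1}|l|^{\rho-1}$. So by \eqref{2.3} the
pairs with $\max(|k|,|l|)>n$ contribute at most $16K^2n^{-\rho}$, for any $\Lambda$.

If $k$ and $l$ are parallel, then $a_{kj}$ and $a_{lj'}$ are orthogonal to $k+l$, and $\Phi=0$.

If they are not parallel, then $\Phi$ has only the Fourier mode $m=k+l$, and it vanishes for
$t\le\tau_*=\max(\tau,\tau')$. For $t>\tau_*$ its component along $a_{mj''}$ equals
$$
b\int_{\tau_*}^te^{-(t-t')\lambda_1}e^{-(t'-\tau_*)\lambda_2}\,dt'
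=b\,\frac{e^{-(t-\tau_*)\lambda_2}-e^{-(t-\tau_*)\lambda_1}}{\lambda_1-\lambda_2},
$$
where $|b|\le|m|$ and
$$
\lambda_1=|m|^2+i\Lambda\omega_{j''}(m),\qquad \lambda_2=|k|^2+|l|^2+i\Lambda(\omega_j(k)+\omega_{j'}(l)).
$$
By \eqref{1.8}, $|\lambda_1-\lambda_2|\ge c(n)\Lambda$ if $|k|,|l|\le n$. For such pairs the component is at most
$C(n)\Lambda^{-1}e^{-(t-\tau_*)}$, so $\|\Phi\|_Y\le C(n)\Lambda^{-1}$ uniformly in $\tau$ and $\tau'$. Altogether,
$$
\|\cB(v^0,v^0)\|_Y\le16K^2n^{-\rho}+C(n)K^2\Lambda^{-1}.
$$
Taking $n$ large and then $\Lambda$ large we get \eqref{2.2}.\qed

\section{Effective equation for a steady force.}\label{s3}
\subsection{The stress of a small-scale flow.}\label{s3.1}
Let $V(y)$ be a real divergence-free trigonometric polynomial with zero mean. For a constant vector $a$ define
$$
\varphi_1=\Delta^{-1}\p_aV,\qquad
\varphi_2=\Delta^{-1}P\big((V\cdot\nabla)\varphi_1+(\varphi_1\cdot\nabla)V\big).
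$$
These are the first two terms of the response of the flow $V$ to a uniform wind $a$. The scalar operator $\Delta^{-1}\p_a$ is
skew-symmetric for real $a$, so the first term carries no Reynolds stress:
\begin{equation}\label{3.1}
\lan V\otimes\varphi_1+\varphi_1\otimes V\ran=0 .
\end{equation}
The stress of the second term is the symmetric matrix
\begin{equation}\label{3.2}
\Sigma_V(a)=\lan V\otimes\varphi_2+\varphi_2\otimes V\ran ,
\end{equation}
which is linear in $a$ and cubic in $V$.

\begin{example}\label{e3.1}
Let $p,q,n$ be mutually orthogonal non-zero integer vectors, and
$$
V=n\,\vartheta+p\,\psi,\qquad \vartheta=\cos(p\cdot y)\cos(q\cdot y),\qquad\psi=\cos(2q\cdot y).
$$
Then $\dv V=0$ and $\Delta\vartheta=-\lambda\vartheta$, where $\lambda=|p|^2+|q|^2$. We have
$\varphi_1=-\lambda^{-1}n\,\p_a\vartheta+p\,\psi_1$, where $\psi_1=\Delta^{-1}\p_a\psi$ is a function of $q\cdot y$. The derivative $\p_n$
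annihilates all these functions, and $\p_p$ annihilates $\psi$ and $\psi_1$. Therefore
$$
\varphi_2=n\,\Delta^{-1}F,\qquad F=-\lambda^{-1}\psi\,\p_p\p_a\vartheta+\psi_1\,\p_p\vartheta .
$$
Each term of $F$ contains a factor $\cos(p\cdot y)$ or $\sin(p\cdot y)$, so $\lan\psi\,\Delta^{-1}F\ran=0$. Next,
$\lan\vartheta\,\psi_1\p_p\vartheta\ran=0$ and
$$
\lan\vartheta\,\psi\,\p_p\p_a\vartheta\ran=-|p|^2(a\cdot p)\lan\vartheta^2\psi\ran=-\tfrac18|p|^2(a\cdot p).
$$
Since $\lan\vartheta\,\Delta^{-1}F\ran=-\lambda^{-1}\lan\vartheta F\ran$, we obtain
\begin{equation}\label{3.3}
\Sigma_V(a)=-\frac{|p|^2}{4\lambda^2}\,(a\cdot p)\;n\otimes n .
\end{equation}
\qed
\end{example}

\begin{lemma}\label{l3.1}
For any $\alpha\in\fS$ there exist $V$ as above and $b\in\R^3$ such that
\begin{equation}\label{3.4}
\Sigma_V(a)=\alpha(a)+(b\cdot a)\Id\qquad\forall\,a .
\end{equation}
\end{lemma}
\noindent{\it Proof.} The maps $\Sigma_V$ form a linear space. Indeed, $\Sigma_{cV}=c^3\Sigma_V$ for real $c$. To add two maps,
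take $V_1$, $V_2$ and set $V=V_1(y)+\nu^{2/3}V_2(\nu y)$ with a large integer $\nu$. The rescaling does not change
$\Sigma_{V_2}$. The expression \eqref{3.2} is a sum over the triples of frequencies of $V$ which add up to zero. The
frequencies of the second summand are non-zero vectors of $\nu\Z^3$, so for large $\nu$ no such triple mixes the two
summands. Hence $\Sigma_V=\Sigma_{V_1}+\Sigma_{V_2}$.

Given a non-zero $p\in\Z^3$, choose a non-zero integer vector $q\perp p$ and let $n=p\times q$. We use \eqref{3.3} twice, the second
time with $q$ and $n$ interchanged, and see that the space contains the map
$$
a\mapsto(a\cdot p)\Big(\frac{n\otimes n}{|n|^2}+\frac{q\otimes q}{|q|^2}\Big)=(a\cdot p)\Big(\Id-\frac{p\otimes p}{|p|^2}\Big).
$$
So \eqref{3.4} can be solved for $\alpha=p\otimes p\otimes p$. These tensors span $\fS$, because a cubic form which vanishes on $\Z^3$
is zero.\qed
\medskip

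The last term in \eqref{3.4} is a pressure and has no effect on the motion. Namely, by the symmetry of $\alpha$,
\begin{equation}\label{3.5}
P_k\,\Sigma_V(a)\,k=P_k\,\alpha(k)\,a .
\end{equation}

\subsection{The theorem.}\label{s3.2}
Let $\alpha\in\fS$ and let $V$ satisfy \eqref{3.4}. For a large even integer $M$ set
$$
U(x)=M^{2/3}V(Mx),\qquad f=-\Delta U+B(U,U),\qquad L=2B(U,\cdot),\qquad\e=M^{\rho-1/3}.
$$
Then $U$ is a steady solution for the force $f$, the operator $-\Delta+L$ is the linearisation at $U$, and
\begin{equation}\label{3.6}
|U|_{\rho-1}\le C\e,\qquad\e\to0\quad\text{as}\quad M\to\infty .
\end{equation}
The operator $L$ is large, but a change of variable close to the identity turns it into $D_\alpha$:

\begin{lemma}\label{l3.2}
For large $M$ there is a real linear operator $G$, bounded in $W^{\rho+1}$, such that $G^2=0$,
\begin{equation}\label{3.7}
|Gv|_r\le C\e|v|_r\qquad\text{for }r=\rho-1\text{ and }r=\rho,
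\end{equation}
and
\begin{equation}\label{3.8}
(-\Delta+L)(1+G)=-\Delta+D_\alpha+\cE,\qquad|\cE v|_{\rho-1}\le C\e|v|_{\rho+1}.
\end{equation}
\end{lemma}

We postpone the proof until Section~\ref{s3.3} and first deduce the following precise form of Theorem~\ref{tB}.

\begin{theorem}\label{t3.3}
For any $\vk\in(0,1]$ there exist $\alpha\in\fS$ and trigonometric polynomials $U,f$ with frequencies in
$2\Z^3\setminus\{0\}$ such that for all $(u_0,g)\in\cF_R$ eq.~\eqref{0.2} has a global strong solution $u$. Moreover,
$\|u-U\|_Y$ is bounded uniformly in the data, $|u(t)-U|_{\rho-1}\to0$ as $t\to\infty$, and
\begin{equation}\label{3.9}
|u(t)-v^0(t)|_{\rho-1}\le\vk\qquad\forall\,t\ge0,
\end{equation}
where $v^0$ solves the linear problem $\dot v^0-\Delta v^0+D_\alpha v^0=g$, $v^0(0)=u_0$.
\end{theorem}
\noindent{\it Proof.} By Lemma~\ref{l1.2} and Theorem~\ref{t2.1} there is a tensor $\alpha$ (we include in it the factor $\Lambda$)
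such that for all data in $\cF_R$ the problem
$$
\dot v-\Delta v+D_\alpha v+B(v,v)=g,\qquad v(0)=u_0,
$$
has a solution with $\|v-v^0\|_Y\le\vk/2$. In particular, $\|v\|_Y\le2K+1$. For this $\alpha$ choose $V$ by Lemma~\ref{l3.1}, and look
for a solution of \eqref{0.2} in the form
$$
u=U+(1+G)y .
$$
Since $(1+G)^{-1}=1-G$, relation \eqref{3.8} shows that \eqref{0.2} is equivalent to
\begin{equation}\label{3.10}
\dot y-\Delta y+D_\alpha y+B(y,y)=g+\cR(y),\qquad y(0)=y_0:=(1-G)(u_0-U),
\end{equation}
where
\begin{equation*}
\begin{split}
\cR(y)={}&-Gg+G(-\Delta+D_\alpha)y-(1-G)\cE y\\
&+B(y,y)-(1-G)B\big((1+G)y,(1+G)y\big).
\end{split}
\end{equation*}
By \eqref{3.7}, \eqref{3.8} and \eqref{1.2}, on any bounded subset of $Y$ the map $\cR:Y\to Z$ and its Lipschitz constant are
bounded by $C\e$. By \eqref{3.6} and \eqref{3.7}, $|y_0-u_0|_{\rho-1}\le C\e$.

For $w=y-v$ the problem \eqref{3.10} takes the form \eqref{1.4} with $\bar v=v$ and
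$$
\Theta(w)=S(\cdot)(y_0-u_0)+\cI\cR(v+w).
$$
Due to \eqref{1.3}, Lemma~\ref{l1.1} with $E=Y$ applies if $M$ is large. It gives a solution $y\in Y$ with $\|y-v\|_Y\le C\e$. The
operator $G$ is bounded in $Y$, so $\|u-U\|_Y$ is bounded uniformly in the data, and $u$ is a global strong solution by
\eqref{1.7}. Further,
$$
|u(t)-v^0(t)|_{\rho-1}\le|U|_{\rho-1}+|Gy(t)|_{\rho-1}+\|y-v\|_Y+\vk/2\le C\e+\vk/2 ,
$$
which is \eqref{3.9} for large $M$. Finally, both $y$ and $\dot y$ belong to $Z$, so $y(t)\to0$ in $W^{\rho-1}$.\qed

\subsection{Proof of Lemma~\ref{l3.2}.}\label{s3.3}
Denote $\mu=M^{-1/3}$, so that $M^{2/3}=\mu^{-2}$ and $\e=\mu M^\rho$. Let $\Pi$ be the projection to the Fourier modes
$|k|<M/2$, and $\Pi'=1-\Pi$. The operator $L$ takes a mode $k$ to the modes $k'=k+Mj$, where $j\ne0$ runs over the finite set of
frequencies of $V$, and the corresponding coefficients are bounded by $C\mu^{-2}|k'|$. In particular, $\Pi L\Pi=0$. If $|k|\ge M/2$, then
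$|k'|\le C|k|$, so
\begin{equation}\label{3.11}
|L\Pi'v|_{\rho-1}+|D_\alpha\Pi'v|_{\rho-1}\le C\mu^{-2}|\Pi'v|_\rho\le C\mu|v|_{\rho+1}.
\end{equation}
Consider the operator
$$
Q=\Delta^{-1}\Pi'L .
$$
Its coefficients are bounded by $C\mu^{-2}/M=C\mu$. For them $|k'|$ is comparable with $M$ if $|k|<M/2$, and with $|k|$ otherwise. Hence for
$|r|\le2$
$$
|Q\Pi v|_r\le C\mu M^r|v|_0,\qquad|Q\Pi'v|_r\le C\mu|v|_r .
$$
As $Q=\Pi'Q$, for large $M$ we may define
$$
G=\sum_{n\ge1}Q^n\Pi,\qquad\text{and then}\qquad|Gv|_r\le C\mu M^r|\Pi v|_0\quad\text{for }|r|\le2 .
$$
For $r=\rho$ this gives \eqref{3.7} at once. For $r=\rho-1<0$ it gives \eqref{3.7} since $M^r\le|k|^r$ on the range of $\Pi$. Clearly
$G=\Pi'G\Pi$, so $G^2=0$.

By construction $G=Q(\Pi+G)$, that is, $-\Delta G+\Pi'L(\Pi+G)=0$. Using also that $\Pi L\Pi=0$ we get
$$
(-\Delta+L)(1+G)=-\Delta+L\Pi'+\Pi LG .
$$
In view of \eqref{3.11} it remains to compare $\Pi LG$ with $D_\alpha\Pi$. The operator $\Pi LG$ preserves the classes of frequencies
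modulo $M\Z^3$, and each class has at most one frequency with $|k|<M/2$. So it is a Fourier multiplier, and it suffices to prove that
\begin{equation}\label{3.12}
\big|\Pi LG(ae^{ik\cdot x})-D_\alpha(ae^{ik\cdot x})\big|_0\le C\mu|k|^2|a|\qquad\text{for }0<|k|<M/2,\ a\perp k .
\end{equation}

Set $\xi=k/M$. For a trigonometric polynomial $\varphi(y)$ with values in $\C^3$ define $Q_\xi\varphi$ by the relations
$(Q_\xi\varphi)_0=0$ and
$$
(Q_\xi\varphi)_j=-i|j+\xi|^{-2}P_{j+\xi}\,(V\otimes\varphi+\varphi\otimes V)_j\,(j+\xi),\qquad j\ne0 .
$$
Then $Q^n(ae^{ik\cdot x})=\mu^ne^{ik\cdot x}(Q_\xi^na)(Mx)$, and therefore
$$
\Pi LQ^n(ae^{ik\cdot x})=i\mu^{n-2}e^{ik\cdot x}P_k\,\Sigma_n(\xi,a)\,k,\qquad
\Sigma_n(\xi,a)=\lan V\otimes Q_\xi^na+Q_\xi^na\otimes V\ran .
$$
The coefficients of $Q_\xi$ are bounded uniformly in $j$ and in $|\xi|\le1/2$. So $|\Sigma_n|\le C^n|a|$, and the terms with $n\ge3$
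contribute to $\Pi LG(ae^{ik\cdot x})$ at most $C\mu|k||a|$.

The matrices $\Sigma_1$ and $\Sigma_2$ are defined for all $a\in\C^3$ and are linear in $a$. They are finite sums of functions which are smooth in the
ball $|\xi|\le1/2$. At $\xi=0$ we have $Q_0a=\varphi_1$ and $Q_0^2a=\varphi_2$, in the notation of Section~\ref{s3.1}. So by
\eqref{3.1} and \eqref{3.2}
$$
|\Sigma_1(\xi,a)|+|\Sigma_2(\xi,a)-\Sigma_V(a)|\le C|\xi||a|=C\mu^3|k||a| .
$$
Thus the term with $n=1$ is at most $C\mu^2|k|^2|a|$. By \eqref{3.5}, the term with $n=2$ differs from $D_\alpha(ae^{ik\cdot x})$ by at most
$C\mu^3|k|^2|a|$. This gives \eqref{3.12} and completes the proof.\qed

\section{Random force.}\label{s4}
In this section we prove Theorem~\ref{tA}. It suffices to prove ii). Indeed, the solution on $[0,T]$ does not depend on the force
and the noise at later times, so i) follows by applying ii) to the force $g$ cut off at the time $T$. Accordingly we assume that $g(t)=0$ for
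$t>T$. Below $\cI$ and $\cB$ correspond to the heat semigroup, i.e. to $\alpha=0$.

\subsection{Construction of the noise.}\label{s4.1}
Let $c_0$ be the constant from \eqref{1.5}. Choose $T_1\ge T$ such that $Ke^{T-T_1}\le c_0/2$, and let $\chi(t)$ be the indicator function of
$[0,T_1]$. Take $U$ and $f$ from Theorem~\ref{t3.3} with $\vk=c_0/2$. Since $|v^0(T_1)|_{\rho-1}\le Ke^{T-T_1}$, by \eqref{3.9} the solution of
\eqref{0.2} satisfies $|u(T_1)|_{\rho-1}\le c_0$. We continue it beyond $T_1$ by \eqref{1.5} and get a field $\bar u$ such that
\begin{equation}\label{4.1}
\bar u=e^{t\Delta}u_0+\cI g+\cI(\chi f)-\cB(\bar u,\bar u),\qquad\|\bar u\|_X\le K_1,
\end{equation}
where $K_1$ does not depend on the data.

The field $f$ is real and divergence free, and its frequencies are even. So it is a finite sum
$$
f=\sum_\ell f_\ell,\qquad f_\ell=c_\ell\,b_\ell\cos(2k_\ell\cdot x+\gamma_\ell),
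$$
where $k_\ell\perp b_\ell$ are non-zero integer vectors and $c_\ell,\gamma_\ell\in\R$. Let $n_\ell$ be non-zero integer multiples of the vectors
$k_\ell\times b_\ell$, chosen to have pairwise different lengths. For a large integer $N$ set $m_\ell=Nn_\ell$ and
$$
e_\ell=-\frac{c_\ell}{|k_\ell|^2}\,b_\ell\sin\big((m_\ell+k_\ell)\cdot x+\gamma_\ell\big)
+a_\ell\cos\big((m_\ell-k_\ell)\cdot x\big),\qquad a_\ell=k_\ell+\frac{|k_\ell|^2}{|m_\ell|^2}\,m_\ell .
$$
We have
$$
b_\ell\cdot(m_\ell\pm k_\ell)=0,\qquad a_\ell\cdot(m_\ell-k_\ell)=0,\qquad a_\ell\cdot(m_\ell+k_\ell)=2|k_\ell|^2 .
$$
So $e_\ell$ is divergence free and $|e_\ell|_0\le C$. It is an eigenfunction of $-\Delta$ with the eigenvalue
$\lambda_\ell=|m_\ell|^2+|k_\ell|^2\in[N^2,CN^2]$. The only non-zero term in $(e_\ell\cdot\nabla)e_\ell$ is the derivative of the first wave along the
second one, which gives
\begin{equation}\label{4.2}
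B(e_\ell,e_\ell)=-f_\ell-c_\ell\,b_\ell\cos(2m_\ell\cdot x+\gamma_\ell).
\end{equation}
We define
\begin{equation}\label{4.3}
h=\sum_\ell\sqrt{2\lambda_\ell}\;e_\ell .
\end{equation}
The solution of the Stokes system with the force $\chi h\dot\beta$ and zero initial data is
$$
z=\sum_\ell\zeta_\ell(t)e_\ell,\qquad\zeta_\ell(t)=\sqrt{2\lambda_\ell}\int_0^te^{-\lambda_\ell(t-t')}\chi(t')\,d\beta(t').
$$
The process $\zeta_\ell$ is centred Gaussian. Its variance equals $1-e^{-2\lambda_\ell t}$ for $t\le T_1$, and for $t\le t'$
\begin{equation}\label{4.4}
0\le\E\,\zeta_\ell(t)\zeta_\ell(t')\le e^{-\lambda_\ell(t'-t)}e^{-2\lambda_\ell(t-T_1)_+}.
\end{equation}
In particular,
\begin{equation}\label{4.5}
\E\int_0^\infty\zeta_\ell^4\,dt\le C,
\end{equation}
and $z\in X$ a.s.

\subsection{End of the proof.}\label{s4.2}
The next lemma says that $z$ acts on the rest of the flow as the force $\chi f$, and in no other way.

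\begin{lemma}\label{l4.1}
There is a random variable $\Xi_N$ such that $\E\,\Xi_N\le CN^{-\rho}$ and a.s.
\begin{equation}\label{4.6}
\|\cI(\chi f+B(z,z))\|_X\le\Xi_N,\qquad\|\cB(z,v)\|_X\le\Xi_N\|v\|_X\quad\forall\,v\in X .
\end{equation}
\end{lemma}
\noindent{\it Proof.} The lengths $|n_\ell|$ are different. So for $\ell\ne\ell'$ and large $N$ the frequencies of $B(e_\ell,e_{\ell'})$ lie in a
shell $cN\le|k|\le CN$. Together with \eqref{4.2} this shows that
$$
\chi f+B(z,z)=\sum_\ell\xi_\ell(t)f_\ell+F,\qquad\xi_\ell=\chi-\zeta_\ell^2,
$$
where $F$ has frequencies in such a shell and $|F|_0\le CN\sum\zeta_\ell^2$. Since
$|e^{t\Delta}F|_\rho\le CN^\rho e^{-c^2N^2t}|F|_0$, the Young inequality and \eqref{4.5} imply that
$$
\E\|\cI F\|_X\le CN^{\rho-1}.
$$
Next, $f_\ell$ is a fixed eigenfunction of $-\Delta$ with the eigenvalue $\lambda=4|k_\ell|^2$. Hence
$$
\E\|\cI(\xi_\ell f_\ell)\|_X^2=\frac{|f_\ell|_\rho^2}{2\lambda}\int_0^\infty\!\!\int_0^\infty e^{-\lambda|t-t'|}\,\E\,\xi_\ell(t)\xi_\ell(t')\,dt\,dt' .
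$$
As $\zeta_\ell$ is Gaussian,
$$
\E\,\xi_\ell(t)\xi_\ell(t')=\E\xi_\ell(t)\,\E\xi_\ell(t')+2\big(\E\,\zeta_\ell(t)\zeta_\ell(t')\big)^2 .
$$
We have $\int_0^\infty|\E\xi_\ell|\,dt\le\lambda_\ell^{-1}$, and by \eqref{4.4} the double integral of the last term is at most $C\lambda_\ell^{-1}$. So
$\E\|\cI(\xi_\ell f_\ell)\|_X\le CN^{-1}$. This takes care of the first estimate in \eqref{4.6}.

To get the second, note that the frequencies $j$ of $z$ satisfy $|j|\ge N$. If $k$ and $k+j$ are non-zero integer vectors, then
$|k||k+j|\ge N/2$. Therefore
$$
|B(z,v)|_{-1-\rho}\le\sum_{k+j\ne0}|k+j|^{-\rho}|z_j||v_k|\le CN^{-\rho}|z|_0|v|_\rho .
$$
The norm of $e^{t\Delta}:W^{-1-\rho}\to W^\rho$ is at most $Ct^{-1/2-\rho}e^{-t/2}$. This function belongs to $L_{4/3}(\R_+)$, since $\rho<1/4$.
By the H\"older inequality and the inclusion $L_{4/3}*L_{4/3}\subset L_2$,
$$
\|\cB(z,v)\|_X\le CN^{-\rho}\Big(\int_0^\infty|z|_0^4\,dt\Big)^{1/4}\|v\|_X .
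$$
It remains to use \eqref{4.5}.\qed
\medskip

Now we look for a solution of \eqref{1.6} in the form $u=z+\bar u+w$. Subtracting \eqref{4.1} we arrive at eq.~\eqref{1.4} with
$\bar v=\bar u$ and
\begin{equation}\label{4.7}
\Theta(w)=-\cI(\chi f+B(z,z))-2\cB(z,\bar u+w).
\end{equation}
By Lemma~\ref{l4.1}, in the space $X$ this map has the Lipschitz constant at most $2\Xi_N$, and $\|\Theta(0)\|_X\le(1+2K_1)\Xi_N$. Consider the event
$$
\Omega_N=\{(2+2K_1)\,\Xi_N\le\eta(K_1)\}.
$$
It does not depend on the data, and by the Chebyshev inequality $\IP(\Omega_N)\ge1-CN^{-\rho}$. On $\Omega_N$ Lemma~\ref{l1.1} with $E=X$ provides
a solution $w\in X$ for every admissible pair $(u_0,g)$. Then $u\in X$ solves \eqref{1.6}, and by \eqref{1.7} it is a global strong solution. Choosing
$N$ so large that $CN^{-\rho}\le\delta$ we get assertion ii) of Theorem~\ref{tA}.\qed

\subsection{Other noises.}\label{s4.3}
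By \eqref{4.3}, $\|h\|_{-\theta}\le CN^{1-\theta}$. So for $\theta>1$ the noise is arbitrarily small in $H^{-\theta}$ when $N$ is large.

The proof of Lemma~\ref{l4.1} uses only the law of each single process $\zeta_\ell$, and not their joint law. So Theorem~\ref{tA} also holds for the noise
$\sum_\ell\sqrt{2\lambda_\ell}\,e_\ell\dot\beta_\ell$ with independent Wiener processes $\beta_\ell$. For large $N$ the eigenvalues $\lambda_\ell$ are
different, so this noise is diagonal in a suitable orthogonal basis of eigenfunctions of the Stokes operator.

Finally, let $\zeta'$ be any Wiener process in $H^s$, for instance one with a non-degenerate covariance, and let us add to the noise the term
$\nu\chi\dot\zeta'$. The corresponding solution of the Stokes system is $\nu z'$, where a.s.
$z'\in C(\R_+;H^s)\cap L_2(\R_+;H^{s+1})\subset X$. The only change in the argument is an extra summand $\nu z'$ in \eqref{4.7}. Its norm in $X$ tends to
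zero in probability as $\nu\to0$. So, for large $N$ and all small enough $\nu$, Theorem~\ref{tA} holds for this noise as well.

\end{document}
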